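\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\renewcommand\Im{\mathop{\rm Im}}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\A{\mathbb A}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Herman rings and small cycles for complex H\'enon maps
near a resonant fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an isolated fixed point of a holomorphic area-preserving map
of $\C^2$ with both multipliers equal to one is always accumulated by Herman
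rings. Neither a real structure nor a twist condition is assumed.
For the map $(x,y)\mapsto(y,x+y^2)$ we also find saddle and elliptic cycles
in every neighbourhood of the origin, and attracting Herman rings for nearby
dissipative maps. This answers the five questions of Buff on small cycles
and Herman rings of this map. In addition we show that every real Jacobian
slightly less than one occurs for a real quadratic H\'enon map
with an attracting Herman ring.

The rings come from an interpolating Hamiltonian and a grading adapted to
its singularity.
\end{abstract}

\section{Introduction}

Near a resonant fixed point, an iterate of an area-preserving map agrees to
all orders with the time-one map of a formal Hamiltonian. Gelfreich and
Gelfreikh~\cite{GG1} classified generic resonant points by working with this
Hamiltonian and ordering its terms with a grading, in general non-linear,
which is adapted to the resonance. In this paper we apply the same idea to a
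problem of complex dynamics: the existence of recurrent motion near such a
point in $\C^2$.

Let $\A_b=\{t\in\C/\Z:|\Im t|<b\}$.

\begin{definition}
A {\em Herman ring} of a holomorphic map $f$, with rotation number
$\theta\in\R\setminus\mathbb Q$, is a holomorphic embedding $K:\A_b\to\C^2$
such that
\[
f(K(t))=K(t+\theta)
\]
and the curve $K(\R/\Z)$ does not bound a holomorphic disc.
\end{definition}

The last condition excludes annuli contained in Siegel discs. We say that
$f$ has {\em small cycles} at a fixed point if every punctured neighbourhood
of this point contains a whole periodic orbit.

Let $f$ be a holomorphic germ of $(\C^2,0)$ which preserves
$\omega=dx\wedge dy$. The local picture depends on the multipliers.

\medskip

\textbf{1. Non-resonant fixed point.}
If the multipliers are off the unit circle, the origin is a saddle and no
other full orbit stays close to it. If $f$ is real, elliptic and has a
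non-zero Birkhoff coefficient, the classical theorems of Birkhoff and Moser
provide small cycles and invariant circles. Analytic invariant circles with
Diophantine rotation numbers extend to Herman rings.

\medskip

\textbf{2. Resonant fixed point.}
If the multipliers are roots of unity, we pass to an iterate and make both of
them equal to one. The real theory applies when there is an invariant real
plane on which the interpolating Hamiltonian has an extremum. A simple
example where it does not apply is the member $B_1$ of the H\'enon family
\[
B_a(x,y)=(ay,\;x+y^2).
\]
The map $B_1^2$ is tangent to the identity, and its Hamiltonian starts with
$(y^3-x^3)/3$. This is the complex form of the third order resonance
of~\cite{GG1}. In the collection of open problems on H\'enon maps,
Buff~\cite{Buff} asked the following questions.
\begin{enumerate}
\item[(Q1)] Does $B_1$ have small cycles?
\item[(Q2)] Does it have both small saddle cycles and small elliptic cycles?
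\item[(Q3)] Does an iterate of $B_1$ have a Herman ring?
\item[(Q4)] Do the rotation numbers of such rings form a set of positive
measure, with $0$ as a density point?
\item[(Q5)] If $\theta$ is such a rotation number and is of bounded type, are
there $a$ arbitrarily close to $1$, with $|a|<1$, for which an iterate of
$B_a$ has a Herman ring with rotation number $\theta$?
\end{enumerate}
To our knowledge these questions have remained open. We answer all five in
the affirmative. For $\tau\ge2$ let
\[
\mathcal D_\tau=\bigl\{\theta\in\R\setminus\{0\}:\
|e^{2\pi ik\theta}-1|\ge|\theta|^\tau|k|^{-\tau}
\ \text{ for all }k\ne0\bigr\}.
\]
The complement of $\mathcal D_\tau$ in $(-\varepsilon,\varepsilon)$ has
measure $O(\varepsilon^\tau)$, so $0$ is a density point of
$\mathcal D_\tau$. Our main result covers fixed points of arbitrary
degeneracy.

\begin{theorem}\label{Thm:main}
Let $f$ be a holomorphic area-preserving germ of $(\C^2,0)$. Suppose that
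both multipliers equal $1$ and that the origin is an isolated fixed point.
Then for every neighbourhood $U$ of the origin and every $\tau\ge2$, each
sufficiently small $\theta\in\mathcal D_\tau$ is the rotation number of a
Herman ring of $f$ contained in $U$.
\end{theorem}

Each iterate of a composition of H\'enon maps has finitely many fixed
points~\cite{FM}. So the theorem applies, after passing to an iterate, at
every periodic point of such a map whose two multipliers are roots of unity.
The case $f=B_1^2$ answers (Q3) and (Q4).

Cycles are more delicate. The real argument finds them as zeros of a periodic
function with zero mean, and a complex-valued function of this kind need not
vanish. For $B_1$ we compute this function, which is exponentially small, and
so answer (Q1) and (Q2).

\begin{theorem}\label{Thm:cycles}
There is $C_*>0$ such that for every large $N$ the map $B_1^{2N}$ has fixed
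points $z_N^\pm\ne0$ whose orbits lie within $O(1/N)$ of the origin and
\[
\tr DB_1^{2N}(z_N^\pm)=2\pm\bigl(C_*+o(1)\bigr)\,i^NN^4e^{-\pi N/(2\sqrt3)}.
\]
For even $N$ both traces are real. Hence one of the two cycles is a saddle
and the other is elliptic.
\end{theorem}

\subsection*{Attracting Herman rings in dissipative families}

If the Jacobian is a constant of modulus less than one, a Herman ring
attracts an open set. Attracting rings are one of the cases in the
classification of recurrent Fatou components by Bedford and
Smillie~\cite{BS}. Their existence was unknown until Krikorian~\cite{Kr}
constructed them for quadratic maps with Jacobian close to a primitive cube
root of unity. He approximates an iterate by a flow and continues a periodic
orbit of the flow by a KAM argument. We follow this general plan with a
different periodic orbit, given by a critical point of the Eisenstein series
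$E_4$. It produces rings in the original, real H\'enon family.

\begin{theorem}\label{Thm:real}
There is $\delta_0<1$ such that for every $\delta\in(\delta_0,1)$ and some
$c\in\R$ the map $(x,y)\mapsto(x^2+c-\delta y,\;x)$ has an attracting Herman
ring in $\C^2$.
\end{theorem}

The same orbit appears in an exponentially thin zone near the cycles of
Theorem~\ref{Thm:cycles}. This leads to an answer to (Q5).

\begin{theorem}\label{Thm:diss}
Let $\theta\in(0,1)$ be Diophantine, for example of bounded type. There are
$a$ arbitrarily close to $1$, with $|a|<1$, such that an iterate of $B_a$ has
an attracting Herman ring with rotation number $\theta$.
\end{theorem}

As in Buff's definition, the iterate is not required to be the first return
map of the ring. In our construction it is a high power of that map.

\subsection*{Structure of the paper}

Section~\ref{Se:prep} contains the versions of two standard tools which we
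need. In Section~\ref{Se:rings} we choose the grading and prove
Theorem~\ref{Thm:main}. Section~\ref{Se:zero} gives a criterion for
dissipative Herman rings and the proof of Theorem~\ref{Thm:real}.
Theorems~\ref{Thm:cycles} and~\ref{Thm:diss} are proved in
Sections~\ref{Se:cycles} and~\ref{Se:diss}.

\section{Interpolation and translated curves\label{Se:prep}}

\subsection{Interpolating vector fields}

We write $\Phi_X^t$ for the flow of a vector field $X$, and
$X_H=H_y\partial_x-H_x\partial_y$. The first lemma is a complex version of
the interpolation used in~\cite{GG1,GG2}.

\begin{lemma}\label{Le:formal}
Under the assumptions of Theorem~\ref{Thm:main} there is a formal series
$H=O(|z|^2)$, $z=(x,y)$, such that $f=\Phi^1_{X_H}$. The Hessian of $H$ at
the origin is degenerate and the Milnor number of $H$ is finite.
\end{lemma}

\begin{proof}
The operator $g\mapsto g\circ f$ is a unipotent automorphism of each algebra
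of jets. Its logarithm is therefore a formal vector field $X$ with nilpotent
linear part. The Taylor coefficients of $(\Phi^t_X)^*\omega-\omega$ are
polynomials in $t$ which vanish on $\Z$. Thus $X$ preserves $\omega$, and
$X=X_H$ with a degenerate Hessian. The Lie series shows that the components
of $f-\id$ lie in the ideal $(H_x,H_y)$. Since the fixed point is isolated,
this ideal has finite codimension.
\end{proof}

The second lemma is a finite order form of the averaging
theorem~\cite{Ne,GV}.

\begin{lemma}\label{Le:interp}
Let $F=\id+O(\theta)$ be holomorphic on a ball centred at $0\in\C^2$, with
constant Jacobian $\delta$. For any fixed $M$ and small $\theta$ there is a
vector field $Y$ on a given smaller ball such that
\[
\dv Y=\log\delta,\qquad Y=F-\id+O(\theta^2),\qquad F=\Phi^1_Y+O(\theta^M).
\]
It depends holomorphically on parameters and is real if $F$ is real.
\end{lemma}

\begin{proof}
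We can change a divergence by a function $d$ by adding
$(\int_0^yd\,dy)\,\partial_y$. Since $\dv(F-\id)=\log\delta+O(\theta^2)$,
this proves the lemma for $M=2$. Suppose $\Phi_Y^{-1}\circ F=\id+w$ with
$w=O(\theta^M)$. This map preserves area, so $\dv w=O(\theta^{2M})$. We make
$w$ divergence free by a correction of this size and add it to $Y$. On a
slightly smaller ball the error becomes $O(\theta^{M+1})$.
\end{proof}

\subsection{Coordinates along a curve\label{Se:chart}}

Let $Z(t)$ be a holomorphic immersion defined near $\R/\Z$. Take a
holomorphic vector $\mathbf n(t)$ with $\omega(Z',\mathbf n)=1$. If
$Z'=(u,v)$ and $u^*(t)=\overline{u(\bar t)}$, our default choice is
$\mathbf n=(-v^*,u^*)/(uu^*+vv^*)$. To the point $Z(t)+\rho\,\mathbf n(t)$ we
assign the {\em adapted coordinates}
\[
(t,r),\qquad r=\rho+\tfrac12\rho^2\omega(\mathbf n',\mathbf n).
\]
Then $\omega=dt\wedge dr$ and the curve is given by $r=0$.

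If $Z$ is a Herman ring of a map with constant Jacobian $\delta$, the map
takes the form $(t+\theta+O(r),\,\delta r+O(r^2))$. Hence the ring is
attracting when $|\delta|<1$.

\subsection{Translated curves}

We need a complex version of R\"ussmann's translated curve theorem~\cite{Ru}
with a polynomial smallness condition. We include a proof, which uses the
Newton scheme of~\cite{CCL}.

\begin{lemma}\label{Le:kam}
For every $\tau\ge2$ there is $C$ with the following property. Let
$0<\gamma\le\frac12$, $\theta\in\R$ and $\delta\in\C$ satisfy
\begin{equation}\label{Eq:dioph}
|e^{2\pi ik\theta}-1|\ge\gamma|k|^{-\tau},\qquad
|e^{2\pi ik\theta}-\delta|\ge\gamma|k|^{-\tau}\qquad(k\ne0).
\end{equation}
Let $F$ be holomorphic on $\A_\gamma\times\{|r|<\gamma\}$, with
$\det DF=\delta$ and $|F-\id|\le1/\gamma$. Suppose that a holomorphic map
$K_0$ and a vector $\beta_0\in\C^2$ satisfy, on $\A_{\gamma/2}$,
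\[
|K_0(t)-(t,0)|\le\gamma^{2C},\qquad
|F(K_0(t))-K_0(t+\theta)-\beta_0|\le\varepsilon\le\gamma^{3C}.
\]
Then there are an embedding $K$ of $\A_{\gamma/4}$ and $\beta\in\C^2$ with
\[
F(K(t))=K(t+\theta)+\beta,\qquad
|K-K_0|+|\beta-\beta_0|\le\gamma^{-C}\varepsilon .
\]
They depend holomorphically on parameters if $F,\delta,K_0,\beta_0$ do. If
$F$ and $K_0$ are equivariant under $(t,r)\mapsto(\bar t+\frac12,\bar r)$ and
$\beta_0$ is real, then $\beta$ is real.
\end{lemma}

\begin{proof}
A subscript $+$ denotes the shift of the argument by $\theta$, and $C_0$
denotes constants which depend on $\tau$ only. Consider an approximate
solution $K=(K^1,K^2)$, $\beta$, with error $e=F\circ K-K_+-\beta$. Let $P$
be the matrix with columns $K'$ and $(0,1/(K^1)')$. Then $\det P=1$. Since
$DF(K)K'=K'_++e'$ and $\det DF=\delta$, we have
\[
P_+^{-1}DF(K)P=\begin{pmatrix}1&S\\0&\delta\end{pmatrix}
+O(\gamma^{-C_0}|e'|),\qquad |S|\le\gamma^{-C_0}.
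\]
We replace $(K,\beta)$ by $(K+P\xi,\beta+b)$, where $\xi$ has zero mean and
\begin{equation}\label{Eq:newton}
\begin{pmatrix}1&S\\0&\delta\end{pmatrix}\xi-\xi_+=P_+^{-1}(b-e).
\end{equation}
By (\ref{Eq:dioph}), the non-zero Fourier modes of the second row determine
$\xi_2$ as an affine function of $b$. Those of the first row then determine
$\xi_1$. The means of the two rows form a linear system for $b$. As long as
$P=I+O(\gamma^{2C-2})$, the matrix of this system is
$I+O(\gamma^{2C-C_0})$. So (\ref{Eq:newton}) has a unique solution.

The new error is bounded by $\gamma^{-C_0}(|e'||\xi|+|\xi|^2)$. At step
$j\ge0$ we reduce the half-width of the annulus by $2^{-j-4}\gamma$. If the
error before this step is $\varepsilon_j$, the corrections and their
derivatives are at most $(2^j/\gamma)^{C_0}\varepsilon_j$, and
$\varepsilon_{j+1}\le(2^j/\gamma)^{C_0}\varepsilon_j^2$. For $C$ large
compared with $C_0$ the bound on $P$ is preserved and the scheme converges
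with the stated estimate. The limit is an embedding because $(K^1)'$ is close
to $1$. Each step is holomorphic in the data and respects the symmetry.
\end{proof}

\section{Herman rings near a resonant point\label{Se:rings}}

Let $H$ be the series of Lemma~\ref{Le:formal} and let $H_M$ be its
truncation at degree $M$. Then
\begin{equation}\label{Eq:trunc}
f=\Phi^1_{X_{H_M}}+O(|z|^M).
\end{equation}
A germ with Milnor number $\mu$ is determined up to a change of coordinates
by its $(\mu+1)$-jet~\cite{AGV}. Hence all $H_M$ with large $M$ are
analytically equivalent, and one resolution serves for all of them.

Let $\Pi$ be a composition of blow-ups over the origin such that the
components $E_j$ of $\{H_M\circ\Pi=0\}$ are smooth and have normal crossings.
The order of vanishing along $E_j$ is a grading of power series. Let $n_j$ be
the order of $H_M\circ\Pi$ and let $\nu_j-1$ be the order of $\Pi^*\omega$.
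We choose a component $E$, with numbers $n$ and $\nu$, such that
\begin{equation}\label{Eq:lct}
\lambda:=\frac\nu n=\min_j\frac{\nu_j}{n_j}.
\end{equation}
The number $\lambda$ is the log canonical threshold of $H_M$.

We claim that $\lambda<1$. If $H=O(|z|^3)$, the first blow-up gives a ratio
at most $2/3$. Otherwise $H=y^2+O(|z|^3)$ in some linear coordinates. After
further blow-ups we may assume that one component corresponds to the weights
$2$ for $x$ and $3$ for $y$. Its ratio is $5/6$. The branches of $\{H_M=0\}$
have ratio $1$. Therefore $E$ is a compact exceptional curve and $n>\nu$.

\begin{remark}
For a generic resonance of order $k\ge5$ the leading part of the Hamiltonian
is $az^2\bar z^2+b(z^k+\bar z^k)$. The non-linear order of~\cite{GG1} is the
minimum of two weighted degrees. Each of them gives weight $2$ to the
Hamiltonian and weight $1$ to the area form, and attains $\lambda=1/2$. Thus
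{\rm(\ref{Eq:lct})} extends that choice to all isolated singularities.
\end{remark}

The next proposition shows that in this grading the leading part of $f$
contains a twist map. The residue form in its proof is the one used by
Varchenko for asymptotics of periods (see~\cite{AGV}). Geodesics on an
exceptional curve were used to study maps tangent to the identity by Abate
and Tovena~\cite{AT}, and by Buff and Raissy in their work on spiralling
domains.

\begin{proposition}\label{Pro:twist}
For every large $M$ there is a holomorphic map
$\Psi:\A_b\times\{|s|<s_0\}\to\C^2$ such that
\[
\Psi(t,0)=0,\qquad H_M\circ\Psi=s^n,\qquad
\Psi^*\omega=T(s)s^{\nu-1}ds\wedge dt,\qquad T(0)\ne0,
\]
and $\Psi(\cdot,s)$ is injective for each $s\ne0$.
\end{proposition}

\begin{proof}
Let $E^\circ$ be $E$ with its intersections with the other components
removed. Near each point of $E^\circ$ the function $H_M\circ\Pi$ has $n$
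holomorphic roots of degree $n$. Their germs form an unbranched covering $W$
of a neighbourhood of $E^\circ$. On $W$ the root is a single-valued function
$s$, with a simple zero along a covering $\Sigma$ of $E^\circ$. Locally the
pull-back of $\omega$ is $s^{\nu-1}ds\wedge\varphi$. The restriction
$\varphi_s$ of $\varphi$ to a level of $s$ is a well defined holomorphic
$1$-form without zeros.

Near a point of $E\cap E_j$ choose coordinates in which
$H_M\circ\Pi=\xi^n\eta^{n_j}$. Then $\Pi^*\omega$ is a unit times
$\xi^{\nu-1}\eta^{\nu_j-1}d\xi\wedge d\eta$, and $s=\xi\eta^{n_j/n}$.
Therefore
\[
\varphi_0=(\text{unit})\cdot\eta^{\,\nu_j-\lambda n_j}\,\frac{d\eta}\eta .
\]
By (\ref{Eq:lct}) the exponent is not negative. So $\varphi_0$ has at most
simple poles on the compact Riemann surface obtained by filling the punctures
of a component of $\Sigma$.

If there is a pole, then $\varphi_0=\mathrm{const}\cdot dw/w$ in a local
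coordinate $w$. If there is none, we use Masur's theorem~\cite{Ma}: the flat
metric of a non-zero holomorphic $1$-form on a compact Riemann surface has a
cylinder of closed regular geodesics. (For a torus this is evident.) Only
finitely many of these geodesics meet the punctures. In both cases $\Sigma$
contains an embedded annulus $\A_b$ on which
$\varphi_0=\mathrm{const}\cdot dt$.

An annulus is Stein, so it is a holomorphic retract of a neighbourhood in
$W$~\cite{Siu}. After reducing $b$, the retraction and the function $s$
identify a neighbourhood with $\A_b\times\{|s|<s_0\}$. Put
$T(s)=\oint\varphi_s$ and take $T(s)^{-1}\int\varphi_s$ as a new coordinate
$t$, reducing $b$ and $s_0$ again. Let $\Psi$ be the projection to $\C^2$.
A point of $W$ with $s\ne0$ is determined by its projection and by the value
of $s$. This gives the injectivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
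In the coordinates of the proposition, $X_{H_M}=\Omega(s)\partial_t$, where
$\Omega(s)=-ns^{n-\nu}/T(s)$. We have $\Psi=O(|s|)$, and the Jacobian of
$\Psi$ is of order $|s|^{\nu-1}$. Hence, over a smaller annulus, $\Psi$ has
local inverses on balls of radius $\mathrm{const}\cdot|s|^{2\nu-2}$, with
Lipschitz constant $O(|s|^{1-\nu})$. By (\ref{Eq:trunc}), for small $s\ne0$
there is a lift
\[
F(t,s)=(t+\Omega(s),\,s)+O(|s|^{M-\nu}),\qquad \Psi\circ F=f\circ\Psi .
\]
Put $r(s)=\int_0^sT(u)u^{\nu-1}du$. The form $\Psi^*(x\,dy)-r\,dt$ is closed
and vanishes on $\{s=0\}$, so it is exact. The map $f$ preserves
$\oint x\,dy$, because it preserves area on a ball. Thus $F$ preserves
$\oint r\,dt$.

Let $\theta\in\mathcal D_\tau$ be small. Since $n>\nu$, the equation
$\Omega(s)=\theta$ has a root $s_\theta$ of order $|\theta|^{1/(n-\nu)}$.
Near it we use $r$ as a coordinate, and we set $r_\theta=r(s_\theta)$.
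Below, $C_1$ denotes exponents independent of $M$. On the disc
$|r-r_\theta|<|\theta|^{C_1}$ we have
\[
F(t,r)=(t+\Omega(r),r)+O(|\theta|^L),\qquad \det DF=1,
\]
where $L\to\infty$ as $M\to\infty$. Both $|r_\theta|$ and $|d\Omega/dr|$ lie
between $|\theta|^{C_1}$ and $|\theta|^{-C_1}$.

Fix $M$ large. For $|r_0-r_\theta|\le|\theta|^{L/2}$ we apply
Lemma~\ref{Le:kam}, with $r-r_\theta$ as the second coordinate,
$\gamma=|\theta|^{C_1}$, $K_0(t)=(t,r_0)$ and
$\beta_0=(\Omega(r_0)-\theta,0)$. Translation by $\beta$ changes
$\oint r\,dt$ by the second component of $\beta$, so this component vanishes.
The first component is holomorphic in $r_0$ and equals
$\Omega(r_0)-\theta+O(|\theta|^{L-C_1})$. By Rouch\'e's theorem it has a
zero. For this $r_0$ we get $F(K(t))=K(t+\theta)$.

Two points with the same image under $\Psi$ have the same value of $s^n$. So
$\Psi$ is injective for $s$ in a narrow sector around $s_\theta$, and
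$\Psi\circ K$ is an embedding. Its image lies within $O(|s_\theta|)$ of the
origin. Finally, $\oint x\,dy=r_\theta(1+o(1))\ne0$ along its core, whereas
this integral vanishes on the boundary of a holomorphic disc.
\end{proof}

\section{Periodic orbits of zero action\label{Se:zero}}

A map with Jacobian $\delta$ multiplies $\oint y\,dx$ by $\delta$. Hence a
Herman ring can exist for $\delta\ne1$ only if this integral vanishes, and
the rings of the previous section cannot be continued to dissipative maps.
We look for loops of zero action for the vector fields
\[
X_p=y\,\partial_x+(6x^2-p/2)\,\partial_y ,
\]
which have the Hamiltonian $G_p=(y^2-4x^3+px)/2$. For a loop on the curve
$G_p=h$ put $A(h,p)=\oint y\,dx$ and $T(h,p)=\oint dx/y$.

\begin{lemma}\label{Le:E4}
For some $p_0\in\R$ the field $X_{p_0}$ has a solution $Z_0$ which embeds an
annulus $\A_b$ in a smooth level $G_{p_0}=h_0$, has $(A,T)=(0,1)$, and
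satisfies $\overline{Z_0(\bar t+\frac12)}=Z_0(t)$. The Jacobian of
$(h,p)\mapsto(A,T)$ at $(h_0,p_0)$ is not zero.
\end{lemma}

\begin{proof}
Let $\wp$ be the Weierstrass function of the lattice $\Z+w\Z$ with
$\mathop{\rm Re}w=\frac12$. Put $p_0=g_2$ and
$Z_0(t)=(\wp,\wp')(t+w/2)$. The lattice is invariant under conjugation, which
gives $p_0\in\R$ and the symmetry. With $Q=e^{2\pi iw}\in(-1,0)$ we have the
classical expansion
\[
\wp(t+w/2)=\mathrm{const}-8\pi^2\sum_{k\ge1}
\frac{k\,e^{\pi ikw}}{1-Q^k}\cos2\pi kt .
\]
Consequently
\[
A=\int_0^1\wp'(t+w/2)^2dt=128\pi^6\sum_{k\ge1}\frac{k^4Q^k}{(1-Q^k)^2}.
\]
This is a constant multiple of $Q\,dE_4/dQ$, where
$E_4=1+240\sum k^3Q^k/(1-Q^k)$. The real function $E_4$ vanishes at
$w=\frac12+\frac{i\sqrt3}2$ and at $w=\frac12+\frac i{2\sqrt3}$, since both
lattices are hexagonal. Rolle's theorem gives a value of $w$ with $A=0$.
(See~\cite{SS} for critical points of modular forms.)

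The scaling $(h,p)\mapsto(l^6h,l^4p)$ multiplies $A$ by $l^5$ and $T$ by
$l^{-1}$. In this direction $dA=0$ and $dT\ne0$ at $(h_0,p_0)$. Since
$\partial A/\partial h=T\ne0$, the two differentials are independent.
\end{proof}

Fix a ball $\mathcal B$ centred at the origin, so large that $Z_0(\R)$ lies
in the ball of half its radius.

\begin{proposition}\label{Pro:diss}
There is $\eta>0$ such that for every $\tau\ge2$ the following holds for all
small $\theta>0$. Let $F_p$, $|p-p_0|<1$, be a holomorphic family of maps on
$\mathcal B$, each with a constant Jacobian $\delta(p)$. Suppose that
\[
|F_p-\id-\theta X_p|\le\eta\theta,\qquad |\delta(p)-1|\ge\theta^\tau,
\]
and that {\rm(\ref{Eq:dioph})} holds for all $\delta(p)$ with
$\gamma=\theta^\tau$. Then some $F_p$ has a Herman ring with rotation number
$\theta$, and some polynomial $1$-form has a non-zero integral over its core.
If $F_p$ is real for real $p$, then $p$ can be taken real.
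\end{proposition}

\begin{proof}
First we find a periodic orbit of the interpolating flow. Take $Y_p$ from
Lemma~\ref{Le:interp} with a large $M=M(\tau)$. The field $V_p=Y_p/\theta$ is
$O(\eta)$-close to $X_p$. Its divergence is the constant
$\kappa(p)=\theta^{-1}\log\delta(p)$, and
$\frac12\theta^{\tau-1}\le|\kappa|\le O(\eta)$. We can write
$V_p=X_G+\kappa y\,\partial_y$ with $G=G_p+O(\eta)$. Along trajectories
$dG=\kappa y\,dx$.

Take a section transversal to $Z_0$ at $Z_0(0)$, with the coordinate $h=G$.
Let $T(h,p)$ be the complex time of return to the section along the loop, and
let $A(h,p)$ be the integral of $y\,dx$ over this piece of trajectory. The
return map is $h\mapsto h+\kappa A$. On a fixed neighbourhood of $(h_0,p_0)$
the functions $A,T$ are $O(\eta)$-close to those of Lemma~\ref{Le:E4}. So for
small $\eta$ the system $(A,T)=(0,1)$ has a locally unique solution
$(h_*,p_*)$, and its Jacobian is bounded away from zero. We obtain a
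$1$-periodic solution $Z=Z_0+O(\eta)$ of $V_{p_*}$.

Next we construct approximate translated curves. Put $v=p-p_*$ and
$\kappa_*=\kappa(p_*)$. In coordinates adapted to $Z$,
\[
V_p=\bigl(1+a(t)r+b(t)v\bigr)\partial_t+\bigl(\kappa_*r+c(t)v\bigr)\partial_r
+O(|r|^2+|v|^2).
\]
Replacing $\mathbf n$ by $\mathbf n+\alpha(t)Z'$ subtracts
$\alpha'+\kappa_*\alpha$ from $a$. As $\kappa_*$ is small, a bounded $\alpha$
with zero mean makes $a$ constant. Let $[b]$ and $[c]$ be the means of $b$
and $c$, and let $\xi_1,\xi_2$ be the periodic solutions with zero mean of
\[
\xi_2'=\kappa_*\xi_2+c-[c],\qquad \xi_1'=a\xi_2+b-[b].
\]
For a small $u=(r_0,v)$ put $K_0(t)=(t+v\xi_1(t),\,r_0+v\xi_2(t))$. Solving
the variational equation we get, for $0\le s\le1$,
\begin{equation}\label{Eq:var}
\Phi^s_{V_p}(K_0(t))=K_0(t+s)+\int_0^se^{s'D}ds'\;Ju+O(|u|^2),
\end{equation}
where
\[
D=\begin{pmatrix}0&a\\0&\kappa_*\end{pmatrix},\qquad
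J=\begin{pmatrix}a&[b]\\\kappa_*&[c]\end{pmatrix}.
\]
For $s=1$ the same displacement can be read from the return map. To first
order its components along the flow and along the section are $1-T$ and
$\kappa_*A$. The trajectory of $K_0(0)$ meets the section at a point $h(u)$,
and the derivative of $u\mapsto(h,p)$ has a bounded inverse. Therefore
$|\det J|\ge\mathrm{const}\cdot|\kappa_*|$.

Now we return to the map. Let $\beta_0(u)$ be the integral term of
(\ref{Eq:var}) at $s=\theta$. It is linear in $u$ and its inverse has norm
$O(\theta^{-\tau})$. For $|u|\le\theta^{M/2}$ we have
\[
F_p(K_0(t))=K_0(t+\theta)+\beta_0(u)+O(\theta^M).
\]
Lemma~\ref{Le:kam} gives curves $K$ and a holomorphic function
$\beta(u)=\beta_0(u)+O(\theta^{M-\tau C})$. For large $M$, Cauchy estimates
show that $u\mapsto u-\beta_0^{-1}(\beta(u))$ is a contraction of the ball
$|u|\le\frac12\theta^{M/2}$. So $\beta$ has a unique zero in this ball, and
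there $F_p(K(t))=K(t+\theta)$.

The field $X_{p_0}$ has no zeros on the curve $G_{p_0}=h_0$. By the
Nullstellensatz there is a polynomial $1$-form which takes the value $1$ on
$X_{p_0}$ along this curve. Its integral over $Z_0$ is $1$, so its integral
over the core of $K$ is not zero. In particular the core bounds no
holomorphic disc.

Finally, let the family be real. Then $\overline{Z(\bar t+\frac12)}$ is a
$1$-periodic solution of $V_{\bar p_*}$ close to $Z_0$. By uniqueness $p_*$
is real and this solution is $Z(t+t_0)$ with a small $t_0$. Applying the
symmetry twice shows that $t_0$ is imaginary, and a shift of $t$ by $t_0/2$
makes $Z$ symmetric. The adapted coordinates and, for real $u$, the maps
$F_p$ and $K_0$ are then equivariant. Thus $\beta(u)$ is real for real $u$,
and its unique zero is real.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:real}]
For $\delta$ close to $1$ we can choose $\theta\in\mathcal D_2$ between
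$\sqrt{1-\delta}$ and $2\sqrt{1-\delta}$. In the recurrence
$w_{k+1}=w_k^2+c-\delta w_{k-1}$ we substitute
\[
w_k=\frac{1+\delta}2+6\theta^2x_k,\qquad
y_k=\frac{x_k-x_{k-1}}\theta,\qquad
c=\frac{(1+\delta)^2}4-3\theta^4p .
\]
This affine change turns the H\'enon map into
\[
F_p(x,y)=(x+\theta y_1,\;y_1),\qquad y_1=\delta y+\theta(6x^2-p/2).
\]
Hence $F_p=\id+\theta X_p+O(\theta^2)$. For $0<\delta<1$ and $|w|=1$ we have
$|w-1|\le2|w-\delta|$. So Proposition~\ref{Pro:diss} applies with $\tau=3$.
\end{proof}

\section{Small cycles\label{Se:cycles}}

Let $N$ be large and put $h=1/N$. After the scaling $(x,y)\mapsto(Nx,Ny)$ the
map $B_1^2$ becomes a map $g$, which is the shear $x\mapsto x+hy^2$ followed
by the shear $y\mapsto y+hx^2$. It is a discretisation, with step $h$, of the
system
\begin{equation}\label{Eq:dixon}
x'=y^2,\qquad y'=x^2 .
\end{equation}
We construct a loop which is invariant under $g$ up to an exponentially small
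error, and then compute the resonant part of this error.

\subsection{A periodic solution of the flow}

The solutions of (\ref{Eq:dixon}) are given by Dixon's elliptic functions. Let
\[
\zeta=e^{2\pi i/3},\qquad \varpi=\frac{1-\zeta}3=\frac12-\frac i{2\sqrt3},
\qquad q=e^{-\pi/(2\sqrt3)},\qquad \mu=e^{-\pi i\varpi}=-iq .
\]

\begin{lemma}\label{Le:dixon}
The functions $x^0(t)=\sum_{k\in\Z}x_k^0e^{2\pi ikt}$ and $y^0(t)=-x^0(-t)$,
where
\begin{equation}\label{Eq:coef}
x^0_k=\frac{2\pi i}{\zeta\mu^{-k}-\zeta^2\mu^k},
\end{equation}
solve {\rm(\ref{Eq:dixon})}. The value $H_0$ of $(y^3-x^3)/3$ on this
solution is real and non-zero.
\end{lemma}

\begin{proof}
On the lattice $\Lambda=\Z+\varpi\Z$ consider the character
$j+l\varpi\mapsto\zeta^l$. By Riemann--Roch there is a unique meromorphic
function $x^0$ with these multipliers, with simple poles on
$\varpi/2+\Lambda$ only, and with residue $-\zeta^2$ at $\varpi/2$. Then
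$y^0$ has the inverse multipliers and residue $-\zeta$ at $\varpi/2$.

The lattice and the character are invariant under multiplication by $\zeta$,
since $\zeta=1-3\varpi$ and $\zeta\varpi=1-2\varpi$. By uniqueness the
expansions in $s=t-\varpi/2$ are $x^0=-\zeta^2/s+O(s^2)$ and
$y^0=-\zeta/s+O(s^2)$. So $(x^0)'-(y^0)^2$ is an entire function with
non-trivial unitary multipliers, and it vanishes. The second equation follows
by changing the sign of $t$.

Shifting the contour in the Fourier integral by $\varpi$ gives
$(\zeta\mu^{2k}-1)x_k^0=-2\pi i\zeta^2\mu^k$, which is (\ref{Eq:coef}). As
$\bar\mu=-\mu$, the function $x^0$ has the symmetry
\begin{equation}\label{Eq:sym}
\overline{x(\bar t)}=x(t+\tfrac12).
\end{equation}
Hence $H_0$ is real. The zero level consists of three lines, which carry no
non-constant periodic solutions, so $H_0\ne0$.
\end{proof}

\subsection{An almost invariant loop}

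For $k$ comparable with $N$ the discretisation changes the coefficients
(\ref{Eq:coef}) by a factor $u(|k|/N)$. The essential point is that $u$ is
positive. Positivity in convolution equations of this type has been used to
prove that separatrices split, see~\cite{HM,Su,GS}.

Let $\phi(\xi)=\pi\xi/\sin\pi\xi$. For all large $A$,
\begin{equation}\label{Eq:volterra}
2|\phi(\xi)|\int_0^1(1-s)^{3/2}e^{-A|\xi|s}\,ds\le\frac9{10}
\qquad(|\xi|\le2/3).
\end{equation}
Indeed, the left-hand side is at most $\frac45|\phi(\xi)|$, and it tends to
zero as $A\to\infty$ uniformly away from $\xi=0$.

\begin{lemma}\label{Le:profile}
There is a holomorphic function $u=1+O(\xi^2)$ on $|\xi|<2/3$, positive on
$[0,2/3)$, such that
\begin{equation}\label{Eq:profile}
u(\xi)=\phi(\xi)\int_0^1u(s\xi)\,u((1-s)\xi)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Write $u=1+v$ and use the norm $\sup|v(\xi)||\xi|^{-3/2}e^{-A|\xi|}$. In the
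equation for $v$ the free term $\phi-1$ has norm $O(A^{-1/2})$. The linear
term has norm at most $9/10$ by (\ref{Eq:volterra}), and the quadratic term
is bounded uniformly in $A$. For large $A$ the contraction principle gives a
solution, which is real on the real axis. At a first positive zero of $u$ the
right-hand side of (\ref{Eq:profile}) would be positive. So there is no such
zero.
\end{proof}

Put $N_0=\lfloor3N/5\rfloor$ and $\langle k\rangle=\max\{1,|k|\}$. For a
trigonometric polynomial $x(t)$ of degree $N_0$ we set $y(t)=-x(-t)$ and
\[
\mathcal E(t)=x(t+h/2)-x(t-h/2)-hy(t)^2 .
\]
The Fourier coefficients of $\mathcal E$ with $|k|\le N_0$ vanish if and only
if
\begin{equation}\label{Eq:galerkin}
\frac{2\pi ik}{\phi(k/N)}\,x_k=\sum_{j+l=-k}x_jx_l\qquad(|k|\le N_0).
\end{equation}

\begin{lemma}\label{Le:galerkin}
For large $N$ the system {\rm(\ref{Eq:galerkin})} has a solution with the
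symmetry {\rm(\ref{Eq:sym})} such that
\[
x_k=x_k^0\,u(|k|/N)+O\bigl(N^{-2}\langle k\rangle^{3/2}q^{|k|}\bigr)
\qquad(|k|\le N_0).
\]
\end{lemma}

\begin{proof}
Let $u_k=u(|k|/N)$ for $|k|\le N_0$ and $u_k=0$ otherwise. Fix $A$ such that
(\ref{Eq:volterra}) holds and $u(\xi)\le e^{A\xi}$ on $[0,3/5]$. We look for
$x_k=x_k^0u_k+v_k$ and use the norms
\[
\|v\|=\max_{|k|\le N_0}\frac{|v_k|}{w_k},\qquad
\|v\|_*=\max_{|k|\le N_0}\frac{|v_k|}{\langle k\rangle w_k},\qquad
w_k=q^{|k|}\langle k\rangle^{3/2}e^{2A|k|/N}.
\]
By (\ref{Eq:coef}), for $k>0$,
\begin{equation}\label{Eq:asym}
x^0_k=2\pi i\zeta^2\mu^k(1+O(q^{2k})),\qquad
x^0_{-k}=-2\pi i\zeta\mu^k(1+O(q^{2k})).
\end{equation}

{\em The residual.} Put $\xi=|k|/N$. By Lemmas~\ref{Le:dixon}
and~\ref{Le:profile}, the residual of (\ref{Eq:galerkin}) at $v=0$ is
\[
\sum_{j+l=-k}x_j^0x_l^0
\left(\int_0^1u(s\xi)u((1-s)\xi)\,ds-u_ju_l\right).
\]
Let $d=\min\{|j|,|l|\}$. If $jl>0$, then $x^0_jx^0_l$ equals a quantity of
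size $O(q^{|k|})$ independent of $j$, times $1+O(q^{2d})$. The corresponding
brackets are $O(\xi^2)$. So is their sum, by the error bound for Riemann sums
of a function of variation $O(\xi^2)$. If $jl\le0$, the product is
$O(q^{|k|+2d})$ and the bracket is $O((|k|+d)^2/N^2)$. Hence the residual is
$O(q^{|k|}\langle k\rangle^2N^{-2})$, and its norm $\|\cdot\|_*$ is
$O(N^{-2})$.

{\em The linear part.} Define
\[
(Lv)_k=\frac{2\pi ik}{\phi(k/N)}v_k-2\sum_{j+l=-k}x_j^0u_jv_l .
\]
We claim that $\|v\|\le\mathrm{const}\cdot\|Lv\|_*$ for large $N$. Splitting
the sum as before we get
\[
\frac{\phi(\xi)}{2\pi|k|w_k}\;2\!\!\sum_{j+l=-k,\ |l|\le N_0}\!\!|x_j^0|u_jw_l
\le\frac{2\phi(\xi)}{|k|}\sum_{j=1}^{|k|}
\Bigl(1-\frac j{|k|}\Bigr)^{3/2}e^{-Aj/N}+O\Bigl(\frac1{|k|}\Bigr).
\]
The summand decreases with $j$. So by (\ref{Eq:volterra}) the right-hand side
is at most $0.95$ for $|k|\ge k_0$, where $k_0$ does not depend on $N$.

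Suppose the claim is false. Then $\|v\|=1$ and $\|Lv\|_*\to0$ along a
sequence $N\to\infty$. By the last estimate the norm of $v$ is eventually
attained at some $|k|<k_0$. A subsequence therefore converges coefficientwise
to a non-zero $v$ with $v_k=O(q^{|k|}\langle k\rangle^{3/2})$. By dominated
convergence $(v(t),-v(-t))$ is a $1$-periodic solution of the variational
equation of (\ref{Eq:dixon}) along $Z^0=(x^0,y^0)$. By homogeneity this
equation has the basis $(Z^0)'$, $Z^0+t(Z^0)'$, and only the multiples of the
first element are periodic. These have the form $(v(t),+v(-t))$. Thus $v=0$,
a contradiction.

{\em The quadratic part.} We have
$|\sum_{j+l=-k}v_j\tilde v_l|\le
\mathrm{const}\cdot q^{|k|}\langle k\rangle^4\|v\|\|\tilde v\|$. So this
bilinear map has norm $O(N^{3/2})$ from $\|\cdot\|$ to $\|\cdot\|_*$.

The square matrix $L$ is invertible by the claim. Since $N^{3/2}N^{-2}\to0$,
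the contraction principle gives a unique solution in a ball of radius
$O(N^{-2})$. The system and the ball are invariant under
$x_k\mapsto(-1)^k\overline{x_{-k}}$. Uniqueness implies (\ref{Eq:sym}).
\end{proof}

\subsection{The return map}

Take the solution from Lemma~\ref{Le:galerkin} and put
$Z(t)=(x(t-h/2),y(t))$. As $N\to\infty$, the loop $Z$ converges to $Z^0$ on a
fixed annulus. The coordinates $(t,r)$ adapted to $Z$ converge as well, on a
fixed neighbourhood of $Z^0(0)$.

It is convenient to include the parameter $a=1+h\alpha$ at this stage. The
scaled map $B_a^2$ is
\[
g_a(x,y)=\bigl(a(x+hy^2),\;ay+h(x+hy^2)^2\bigr).
\]
For $\alpha$ in a small fixed disc, $g_a^N$ converges uniformly on a complex
neighbourhood of the loop to the time-one map of
\begin{equation}\label{Eq:limit}
x'=y^2+\alpha x,\qquad y'=x^2+\alpha y .
\end{equation}
We write $g_a^N(t,r)=(t+P,\,r+Q)$, and we set $\sigma=1/(3H_0)$ and
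$\rho=q^{0.58N}$.

\begin{proposition}\label{Pro:return}
As $N\to\infty$ and $(r,\alpha)\to0$, uniformly for $t$ in a small fixed
disc,
\begin{align}
P&=(\sigma+o(1))\,r+O(\rho+|\alpha|),\qquad \partial_rP=\sigma+o(1),
\label{Eq:P}\\
Q&=m\cos2\pi Nt+(\sigma^{-1}+o(1))\,\alpha+O(\rho^2+|r|^2).\label{Eq:Q}
\end{align}
Here $m=-4(2\pi)^4(I+o(1))N^3\mu^N$ with a constant $I>0$.
\end{proposition}

\begin{proof}
First let $\alpha=0$ and $r=0$. The first shear takes $Z(t)$ to
$(x(t+h/2),y(t))$ with the error $(-\mathcal E(t),0)$. The second takes the
latter point to $Z(t+h)$ with the error $(0,-\mathcal E(-t-h/2))$. Continuing,
we get a closed chain $Z_0(t),\dots,Z_{2N}(t)$ with $Z_0=Z_{2N}=Z$. Let
$e_j(t)$ be the error made on arrival at $Z_j(t)$.

The function $\mathcal E$ consists of the modes of $-hy^2$ with $|k|>N_0$.
Hence $e_j$ and $e_j'$ are $O(q^{0.59N})$ on a thin fixed annulus.
Compositions of at most $2N$ consecutive shears have bounded first and second
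derivatives near the loop, because they approximate the flow on a complex
neighbourhood. Let $D_j$ be the derivative at $Z_j$ of the composition of the
remaining shears. Then
\[
g^N(Z)-Z=\sum_jD_je_j+O(\rho^2),\qquad Z'=D_jZ_j'+O(\rho),\qquad
\sum_j|e_j|=O(\rho).
\]
Thus $P$ and $Q$ are $O(\rho)$. We have $dr=\omega(Z',\cdot)$ at $Z$, and the
$D_j$ preserve $\omega$. Therefore
\[
Q=\sum_j\omega(Z_j',e_j)+O(\rho^2).
\]
Put $\mathcal G=y'\mathcal E$. Since $x'(t)=y'(-t)$, the sum equals
\[
\sum_{l=0}^{N-1}\bigl(\mathcal G(t+lh)-\mathcal G(-t-h/2-lh)\bigr).
\]
Only the modes divisible by $N$ survive the summation. The degree of
$\mathcal G$ is at most $3N_0<2N$, and the constant terms cancel. So the sum
is exactly $m\cos2\pi Nt$, where $m=2N(\mathcal G_N+\mathcal G_{-N})$.

The coefficient $\mathcal G_N$ is given by
\[
\mathcal G_N=-2\pi ih\sum k_3\,y_{k_1}y_{k_2}y_{k_3},
\]
where $k_1+k_2+k_3=N$, $|k_j|\le N_0$ and $k_1+k_2>N_0$. In particular $k_1$
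and $k_2$ are positive. The terms with $k_3\le0$ contribute $O(Nq^N)$ to the
sum. For $k>0$, Lemma~\ref{Le:galerkin} and (\ref{Eq:asym}) give
\[
y_k=2\pi i\zeta\mu^k\bigl(u(k/N)+O(q^{2k}+N^{-1/2})\bigr).
\]
So the remaining terms form a Riemann sum, and
$\mathcal G_N=-(2\pi)^4(I+o(1))N^2\mu^N$, where
\[
I=\iint\xi_3\,u(\xi_1)u(\xi_2)u(\xi_3)\,d\xi_1d\xi_2,\qquad
\xi_3=1-\xi_1-\xi_2 .
\]
The domain of integration is $\xi_1,\xi_2\le\frac35$,
$0\le\xi_3\le\frac25$. Lemma~\ref{Le:profile} implies $I>0$. In
$\mathcal G_{-N}$ the factor $\zeta^3$ is replaced by $(-\zeta^2)^3$ and
$k_3$ changes sign. Hence $\mathcal G_{-N}$ has the same asymptotics, and the
formula for $m$ follows.

It remains to find the derivatives at $r=\alpha=0$. On the level $H$ of
$(y^3-x^3)/3$ the period of (\ref{Eq:dixon}) is $(H/H_0)^{-1/3}$, and
$H=H_0+r+O(r^2)$ in the limit coordinates. Thus $\partial_rP\to\sigma$. Along
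(\ref{Eq:limit}) we have $H'=3\alpha H$, so $\partial_\alpha Q\to3H_0$.
Finally, $\partial_tP$ and $\partial_tQ$ are $O(\rho)$ by Cauchy estimates,
and $\det Dg^N=1$ gives $\partial_rQ=O(\rho)$. The second derivatives are
bounded, so Taylor's formula completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:cycles}]
Let $\alpha=0$. For small $r$ the equation $P=0$ has a unique solution
$r=R(t)=O(\rho)$. The fixed points of $g^N$ correspond to the zeros of
\[
Q(t,R(t))=m\cos2\pi Nt+O(\rho^2).
\]
Since $\rho^2=q^{1.16N}=o(|m|)$, Rouch\'e's theorem gives exactly one zero
$t_\pm=\pm h/4+o(h)$ in each of the discs $|t\mp h/4|<h/8$. The orbits of the
corresponding points $z_\pm$ follow the loop $Z$. In the original variables
they are therefore non-zero and of size $O(1/N)$. As $\det Dg^N=1$,
\[
\tr Dg^N(z_\pm)-2=-\det(Dg^N-I)=\partial_rP\cdot\frac d{dt}Q(t,R(t))
=\mp2\pi N\sigma m\,(1+o(1)).
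\]
Up to the labelling of the two points, this is the stated formula.

Let $N$ be even. The map $g$ is real, so $\bar z_\pm$ is also fixed by $g^N$.
By (\ref{Eq:sym}), $\bar z_\pm=Z(\bar t_\pm+\frac12)+O(\rho)$. Hence the fixed
point $g^{N/2}(\bar z_\pm)$ equals $Z(\bar t_\pm)+O(\rho)$, and by uniqueness
it is $z_\pm$. Each cycle is thus invariant under conjugation and its trace
is real. One trace is greater than $2$ and the other lies in $(-2,2)$.
\end{proof}

\begin{remark}
This computation uses the specific form of $B_1$. We do not claim that every
germ covered by Theorem~\ref{Thm:main} has small cycles.
\end{remark}

\section{The dissipative family\label{Se:diss}}

In this section we prove Theorem~\ref{Thm:diss}. An exponentially small
change of $a$ makes the two cycles collide. Near the collision the return map
satisfies the assumptions of Proposition~\ref{Pro:diss}.

Let $N$ be even. Then $m=\pm|m|(1+o(1))$. We choose $t_0\in\{0,h/2\}$ such
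that $\sigma m\cos2\pi Nt_0=|\sigma m|(1+o(1))$, and put
\[
\varepsilon=\sqrt{2\pi N|\sigma m|},\qquad
\chi=2\pi N(t-t_0),\qquad
v=\frac{2\pi N\sigma}\varepsilon\,r,\qquad
\alpha=-|\sigma m|\,b .
\]
Here $\varepsilon$ is of order $N^2q^{N/2}$. For bounded $\chi,v,b$ we have
$r=O(\varepsilon/N)$ and $\alpha=O(\varepsilon^2/N)$. Also
$N\rho=o(\varepsilon)$. Hence the remainders in (\ref{Eq:P}) and (\ref{Eq:Q})
are $o(\varepsilon/N)$ and $o(\varepsilon^2/N)$ respectively, and $g_a^N$
takes the form
\[
(\chi,v)\mapsto(\chi,v)+\varepsilon\,(v,\;\cos\chi-b)+o(\varepsilon),
\]
uniformly on bounded sets. The leading term describes a pendulum with a
torque, whose two equilibria merge at $b=1$. For a small fixed $s>0$ we
substitute
\[
\chi=-12s^2x,\qquad v=-12s^3y,\qquad b=1-6s^4p .
\]
For $(x,y)\in\mathcal B$ and $|p-p_0|<1$ the map becomes
\[
F_p=\id+\varepsilon s\,\bigl(X_p+O(s^4)+o(1)\bigr).
\]

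Let $l$ be the integer part of $\theta/(\varepsilon s)$ and put
$\theta_1=\theta/l$. Then $\theta_1/(\varepsilon s)\to1$. If $s$ is small
enough and $N$ is large, $|F_p-\id-\theta_1X_p|\le\eta\theta_1$. Since
\[
|e^{2\pi ik\theta}-1|\le l\,|e^{2\pi ik\theta_1}-1|
\]
and $\theta$ is Diophantine, $\theta_1\in\mathcal D_\tau$ for some
$\tau\ge3$ independent of $N$.

All our changes of coordinates have constant Jacobians. So the Jacobian of
$F_p$ is $\delta(p)=a^{2N}=(1+h\alpha)^{2N}$. As $b$ is close to $1$, we have
$|a|<1$, and $1-|\delta(p)|$ is of order $\varepsilon^2/N$. For large $N$
this exceeds $\theta_1^3$, which gives both conditions on $\delta(p)$.

By Proposition~\ref{Pro:diss}, for some $p$ the map $B_a^{2N}$ has an
embedded invariant annulus with rotation number $\theta_1$. By the maximum
principle, a holomorphic disc bounded by its core would lie in a small ball
on which the coordinates $(t,r)$ are defined. The $1$-form of the proposition
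is holomorphic on this ball and has a non-zero integral over the core. So
there is no such disc, and the annulus is a Herman ring. It is attracting
because $|a|<1$. The iterate $B_a^{2Nl}$ rotates it by $l\theta_1=\theta$.
Finally, $a\to1$ as $N\to\infty$, which proves the theorem.\qed

\begin{thebibliography}{99}

\bibitem{AT} M.~Abate, F.~Tovena, Poincar\'e--Bendixson theorems for
meromorphic connections and holomorphic homogeneous vector fields,
J. Differential Equations 251 (2011).

\bibitem{AGV} V.~I.~Arnold, S.~M.~Gusein-Zade, A.~N.~Varchenko,
Singularities of Differentiable Maps, vols.~I, II, Birkh\"auser, 1985, 1988.

\bibitem{BS} E.~Bedford, J.~Smillie, Polynomial diffeomorphisms of $\C^2$.
II: Stable manifolds and recurrence, J. Amer. Math. Soc. 4 (1991).

\bibitem{Buff} X.~Buff, H\'enon maps tangent to the identity, in:
J.~X\'enelkis de H\'enon, H\'enon maps: a list of open problems,
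arXiv:2312.03907.

\bibitem{CCL} R.~Calleja, A.~Celletti, R.~de la Llave, A KAM theory for
conformally symplectic systems: efficient algorithms and their validation,
J. Differential Equations 255 (2013).

\bibitem{FM} S.~Friedland, J.~Milnor, Dynamical properties of plane
polynomial automorphisms, Ergodic Theory Dynam. Systems 9 (1989).

\bibitem{GG1} V.~Gelfreich, N.~Gelfreikh, Unique resonant normal forms for
area-preserving maps at an elliptic fixed point, Nonlinearity 22 (2009)
783--810; arXiv:0809.1614.

\bibitem{GG2} V.~Gelfreich, N.~Gelfreikh, Unique normal forms for area
preserving maps near a fixed point with neutral multipliers,
Regul. Chaotic Dyn. 15 (2010); arXiv:0912.2922.

\bibitem{GS} V.~Gelfreich, D.~Sauzin, Borel summation and splitting of
separatrices for the H\'enon map, Ann. Inst. Fourier 51 (2001).

\bibitem{GV} V.~Gelfreich, A.~Vieiro, Discrete averaging for discrete time
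dynamical systems, arXiv:2603.10737.

\bibitem{HM} V.~Hakim, K.~Mallick, Exponentially small splitting of
separatrices, matching in the complex plane and Borel summation,
Nonlinearity 6 (1993).

\bibitem{Kr} R.~Krikorian, Existence of exotic rotation domains and Herman
rings for quadratic H\'enon maps, preprint, 2025.

\bibitem{Ma} H.~Masur, Closed trajectories for quadratic differentials with
an application to billiards, Duke Math. J. 53 (1986).

\bibitem{Ne} A.~I.~Neishtadt, The separation of motions in systems with
rapidly rotating phase, J. Appl. Math. Mech. 48 (1984).

\bibitem{Ru} H.~R\"ussmann, Kleine Nenner I: \"Uber invariante Kurven
differenzierbarer Abbildungen eines Kreisringes, Nachr. Akad. Wiss.
G\"ottingen Math.-Phys. Kl. II (1970).

\bibitem{SS} H.~Saber, A.~Sebbar, On the critical points of modular forms,
J. Number Theory 132 (2012).

\bibitem{Siu} Y.-T.~Siu, Every Stein subvariety admits a Stein neighborhood,
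Invent. Math. 38 (1976).

\bibitem{Su} Yu.~B.~Suris, On the complex separatrices of some standard-like
maps, Nonlinearity 7 (1994).

\end{thebibliography}

\end{document}
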